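# INVARIANT FIELDS OF ADJOINT GROUPS OF TYPE D

Claude

*Autonomous unpublished manuscript*

**Abstract** Let $G$ be an adjoint simple group of type $D_\ell$ over a field $F$ of characteristic not 2, acting on $r$ copies of its Lie algebra $\mathfrak g$. For split $G$ and $\ell=3$, the invariant field $F(\mathfrak g^r)^G$ is, up to $r$ indeterminates, the center of the generic division algebra of degree 4, which Formanek proved rational. We prove that $F(\mathfrak g^r)^G$ is rational for all odd $\ell$ and $r\ge 2$, and for all $\ell\equiv 2 \pmod 4$ and $r\ge 3$. In particular, the stable form of Noether's problem has a positive answer for every adjoint group of type $D_\ell$ with $\ell$ not divisible by 4.

## Introduction

We fix a ground field $F$ whose characteristic is different from 2. Let $G$ be an adjoint simple group over $F$ with Lie algebra $\mathfrak g$. For $r\ge2$ the action of $G$ on $\mathfrak g^r=\mathfrak g\oplus\dots\oplus\mathfrak g$ is generically free, and one asks whether $F(\mathfrak g^r)^G$ is rational, that is, purely transcendental over $F$. For $PGL_n$ this is essentially Procesi's problem on generic matrices. The weaker question of stable rationality has the same answer for all generically free representations, and is known as Noether's problem for $G$. A survey is [CS].

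We recall what is known for the split classical groups. The center of the generic division algebra of degree $n$ is rational for $n=2$ ([P]), for $n=3,4$ ([F1], [F2]) and, by recent work of Belmans, for $n=5$ ([Be]). It is stably rational when $n$ divides 420 ([BL], [K], [Sc]). In type $B$ the adjoint group is special orthogonal, and stable rationality is classical ([CS], §4). Saltman [S] proved stable rationality for $PSp_n$ and for the disconnected group $PO_n$ when $8\nmid n$, and rationality of their invariants on pairs of matrices when $4\nmid n$. For $n\equiv 8\pmod{16}$ see [ST] and [Bn].

These results leave out the adjoint group $PSO_n$ of type $D_\ell$, where $n=2\ell$. Its invariant field is a quadratic extension of that of $PO_n$, generated by a Pfaffian. The two fields are thus related as are the invariant fields of the alternating and symmetric groups, and rationality of the smaller does not give that of the larger. Over $\mathbb C$, the unramified cohomology of the larger field vanishes in degrees 2 and 3 (Bogomolov, see [CS], §9, and Merkurjev [M]). We know of no earlier proof of its stable rationality for any $\ell\ge5$. Our result is:

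**Theorem.** *Let $G$ be an adjoint absolutely simple group of type $D_\ell$ over $F$, where $\ell\ge3$.*

*a) If $\ell$ is odd, then $F(\mathfrak g^r)^G/F$ is rational for all $r\ge2$.*

*b) If $\ell\equiv2\pmod4$, then $F(\mathfrak g^r)^G/F$ is rational for all $r\ge3$, and $F(\mathfrak g^2)^G$ becomes rational after adjoining $8\ell-16$ indeterminates.*

*c) In both cases, $F(V')^G/F$ is stably rational for every generically free representation $V'$ of $G$.*

Parts b) and c) are contained in 2.4, and part a) is 4.3. We do not settle the case $4\mid\ell$, nor rationality for $r=2$ in b). Two consequences can be stated at once.

**Corollary.** *Let $n\ge6$ be even and not divisible by 8.*

*a) The invariant field of $PSO_n$ acting by conjugation on $r\ge2$ copies of $M_n(F)$ is rational.*

*b) The $SO_n(\mathbb C)$ character variety of the free group of rank $r$ is rational for $r\ge3$. If $n\equiv2\pmod 4$, it is also rational for $r=2$.*

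*Proof.* The representation in a) is $\mathfrak g^2\oplus V'$ with $\dim V'\ge n(n+1)$, so 2.4 b) applies. In b), general conjugation orbits in $SO_n^r$ are closed, so the character variety has function field $\mathbb C(SO_n^r)^{PSO_n}$. The Cayley transform identifies this field with $\mathbb C(\mathfrak g^r)^{PSO_n}$. ∎

The proof has two halves. In sections one and two we show that $F(\mathfrak g\times \mathrm{Gr})^G$ is rational for a suitable Grassmannian $\mathrm{Gr}$. A normal form turns the Pfaffian into the square root of a product of determinants of symmetric matrices, and the main step replaces this product by the determinant of one unconstrained matrix. In sections three and four we remove the Grassmannian when $\ell$ is odd. There we use a technique from [S], §§3–4: lattices supply indeterminates inside the invariant field, and a torsor is trivialized by means of an extension of odd degree. The lattice we need is the one used for $PGL_n$ in [LL] and [LRRS].

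We now set up notation and collect some standard facts. Varieties are geometrically integral and quasi-projective, and groups are smooth linear algebraic groups. If $H$ acts on $X$, then $F(X)^H$ consists of the elements of $F(X)$ fixed by $H(\bar F)$. Kernels and stabilizers are taken as schemes.

An action is *generically free* if stabilizers are trivial on a dense open set. Equivalently, some dense invariant open set is the total space of an $H$ torsor ([BF], §4). Its generic fiber is an $H$ torsor over $F(X)^H$, the *generic torsor*. A faithful action of a torus is generically free. Hence so is an action of a group $H$ whose identity component is a torus $T$, provided $T$ acts faithfully on $X$ and $H/T$ acts faithfully on $\bar F(X)^T$. We write ${}_\xi Y$ for the twist of an $H$ variety $Y$ by an $H$ torsor $\xi$.

**Proposition 0.1.** *Suppose $H$ acts generically freely on $X$. Let $K=F(X)^H$ and let $\xi$ be the generic torsor.*

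*a) If $Y$ is an $H$ variety, then $F(X\times Y)^H=K({}_\xi Y)$.*

*b) If $\mathcal E$ is an $H$ equivariant vector bundle of rank $s$ over a dense invariant open subset of $X$, then $F(\mathcal E)^H/K$ is rational of transcendence degree $s$.*

Both parts follow from descent along the torsor. Part b) is the no-name lemma (e.g. [CS], §3).

**Lemma 0.2.** *Let $H$ be the adjoint group of a symplectic form or of an even dimensional quadratic form. Let $T$ be a maximal torus with normalizer $N$, and let $\mathfrak h\supset\mathfrak t$ be the Lie algebras of $H$ and $T$. For any $H$ variety $Y$,*
$$F(\mathfrak h\times Y)^H=F(\mathfrak t\times Y)^N.$$
*If $T$ acts faithfully on $Y$, then $H$ acts generically freely on $\mathfrak h\times Y$.*

*Proof.* Let $\mathfrak t^0\subset\mathfrak t$ consist of the elements with distinct eigenvalues in the standard representation. The centralizer in $\mathfrak h$ of $x\in\mathfrak t^0$ is $\mathfrak t$, and $\mathfrak h=\mathfrak t\oplus[\mathfrak h,x]$. So $H\times^N\mathfrak t^0\to\mathfrak h$ is injective on geometric points and étale, hence an open immersion. Both statements follow, since $N/T$ acts faithfully on $\mathfrak t$. ∎

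**Lemma 0.3.** *Let $R$ be a torus over a field $K$ with character lattice $\Lambda$. Suppose $\Lambda\oplus P_1\cong P_2$, where the $P_i$ are permutation lattices for the Galois group. Then every $R$ torsor over $K$ is trivial, and $K(R)$ becomes rational over $K$ after adjoining $\operatorname{rank}P_1$ indeterminates.*

*Proof.* We have $R\times R_1\cong R_2$, where each $R_i$ is the multiplicative group of an étale algebra. The $R_i$ are rational, and have trivial $H^1$ by Hilbert's theorem 90. ∎

The group $G$ of the theorem is an inner form of a quasi-split group $G_0$. As $G_0$ is adjoint, $G$ and $\mathfrak g$ arise by twisting with a cocycle taking values in $G_0$. This cocycle acts trivially on the invariant field over a separable closure, so $F(\mathfrak g^r)^G\cong F(\mathfrak g_0^r)^{G_0}$. Since $\ell\ne4$, the group $G_0$ is the adjoint group of a quadratic form ([KMRT], §§26–27). We therefore assume from now on that
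$$G=SO(Q)/\{\pm1\},\qquad \mathfrak g=\{x\in M_n: Qx\text{ is skew symmetric}\},$$
where $Q$ is a nonsingular symmetric matrix of size $n=2\ell$ over $F$. Put $V=F^n$ and $\delta=\det Q$. Write
$$n=dm,\qquad d\in\{2,4\},\qquad m\ge3\text{ odd},$$
and let $\mathrm{Gr}$ be the Grassmannian of $d$ dimensional subspaces of $V$.

**Lemma 0.4.** *If $\xi$ is a $G$ torsor over a field $K\supset F$, then ${}_\xi\mathrm{Gr}$ is rational over $K$, of dimension $d(n-d)$.*

*Proof.* The central simple algebra $A={}_\xi M_n$ has an involution of the first kind. Its index is therefore a power of 2, and so divides $d$. Thus $A\cong M_m(D)$ with $D$ central simple of degree $d$. The variety ${}_\xi\mathrm{Gr}$ parametrizes the free rank one $D$ submodules of $D^m$. Those generated by a vector $(1,a_2,\dots,a_m)$ form an open subset isomorphic to the affine space $D^{m-1}$. ∎

## Section One: A normal form

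Our first task is to describe $F(\mathfrak g\times\mathrm{Gr})^G$ using only $d\times d$ matrices. The tool is the block Lanczos process of linear algebra, which makes an operator block tridiagonal once a starting subspace is given.

Let $\mathrm{Sym}$ and $\mathrm{Alt}$ be the spaces of symmetric and skew symmetric $d\times d$ matrices. The group $GL_d$ acts on both, on the right, by $S\mapsto g^TSg$. Let $\mathcal M$ be the space of $n\times d$ matrices, with $SO(Q)$ acting on the left and $GL_d$ on the right. For $f,f'\in\mathcal M$ set $\langle f,f'\rangle=f^TQf'$.

Let $Z$ consist of all $(f_1,\dots,f_m)\in\mathcal M^m$ which form an invertible $n\times n$ matrix and satisfy $\langle f_i,f_j\rangle=0$ for $i\ne j$. Define
$$X=\{(S_1,\dots,S_m,w)\in\mathrm{Sym}^m\times\mathbb A^1:\ \det S_1\cdots\det S_m=\delta w^2\ne0\}.$$
An element $g\in GL_d$ acts on each $S_i$ as above and multiplies $w$ by $\det(g)^m$. There is a $GL_d$ equivariant map $Z\to X$ given by
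$$S_i=\langle f_i,f_i\rangle,\qquad w=\det(f_1,\dots,f_m).$$
It is an $SO(Q)$ torsor, because it is the restriction to block diagonal matrices of the torsor
$$GL_n\to\{(S,w):S=S^T,\ \det S=\delta w^2\ne0\},\qquad h\mapsto(h^TQh,\det h).$$
The product of the $\det S_i$ is not a square over $\bar F$. So $X$, and hence $Z$, is geometrically integral.

**Proposition 1.1.** *The varieties $Z\times\mathrm{Alt}^m$ and $\mathfrak g\times\mathcal M$ are birationally isomorphic, equivariantly for $SO(Q)\times GL_d$. Here $SO(Q)$ acts trivially on $\mathrm{Alt}$ and $GL_d$ acts trivially on $\mathfrak g$.*

*Proof.* Given $(f_i)\in Z$ and $(\omega_i)\in\mathrm{Alt}^m$, define $x\in M_n$ by
$$xf_i=f_{i+1}+f_iS_i^{-1}\omega_i-f_{i-1}S_{i-1}^{-1}S_i,\tag{1}$$
omitting the first term if $i=m$ and the last if $i=1$. Equivalently,
$$\langle f_{i+1},xf_i\rangle=S_{i+1},\qquad\langle f_i,xf_i\rangle=\omega_i,\qquad\langle f_i,xf_{i+1}\rangle=-S_{i+1},\tag{2}$$
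and $\langle f_j,xf_i\rangle=0$ when $|i-j|>1$. This block matrix is skew symmetric, so $x\in\mathfrak g$. We obtain an equivariant morphism $((f_i),(\omega_i))\mapsto(x,f_1)$.

Let $\Omega\subset\mathfrak g\times\mathcal M$ be the open set of $(x,f)$ such that, for each $i\le m$, the $di$ columns of $f,xf,\dots,x^{i-1}f$ have nonsingular Gram matrix. Write $L_i$ for their span, and put $L_0=0$. For a pair in the image of our morphism, (1) shows that $L_i$ is spanned by the columns of $f_1,\dots,f_i$. So the image lies in $\Omega$.

Conversely, take $(x,f)\in\Omega$. Let $f_i$ be the orthogonal projection of $x^{i-1}f$, column by column, onto $L_{i-1}^\perp$. Then $(f_i)\in Z$ and $f_1=f$. Put $\omega_i=\langle f_i,xf_i\rangle\in\mathrm{Alt}$. For $i<m$ the columns of $xf_i-f_{i+1}$ lie in $L_i$, because $xL_{i-1}\subset L_i$. Hence $\langle f_j,xf_i\rangle$ equals $S_{i+1}$ for $j=i+1$ and vanishes for $j>i+1$. The blocks with $j<i$ are determined by skew symmetry. Thus (2), and so (1), holds. This construction is an inverse morphism on $\Omega$. ∎

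The matrices of rank $d$ in $\mathcal M$ form a $GL_d$ torsor over $\mathrm{Gr}$. Taking invariants of $SO(Q)\times GL_d$ in 1.1, we have:

**Corollary 1.2.** $F(\mathfrak g\times\mathrm{Gr})^G\cong F(X\times\mathrm{Alt}^m)^{GL_d}$.

## Section Two: From many determinants to one

Since $d$ is even, rescaling the $S_i$ does not change the square class of $\det S_1\cdots\det S_m$, so we cannot solve the equation of $X$ that way. Instead we multiply the $S_i$ together. Let
$$B=\{(b,u)\in M_d\times\mathbb A^1:\ \det b=\delta u^2\ne0\},$$
with $g\in GL_d$ acting by $(b,u)\mapsto(g^Tbg,\det(g)u)$. No symmetry is required of $b$. The next lemma rests on the classical description of the ways to write a matrix as a product of two symmetric matrices (Frobenius; see [TZ]).

**Lemma 2.1.** *The variety $X$ is $GL_d$ equivariantly birational to an equivariant vector bundle of rank $d$ over a dense open subset of $B\times\mathrm{Sym}^{m-2}$.*

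*Proof.* For a point of $X$, set
$$c=S_1S_2^{-1}S_3\cdots S_{m-2},\qquad b=c\,S_{m-1}^{-1}S_m,\qquad u=\frac{w}{\det S_2\det S_4\cdots\det S_{m-1}}.$$
The exponents in $c$ alternate, and $c=S_1$ if $m=3$. Since $m$ is odd, $g\in GL_d$ sends $c$, $b$, $u$ to $g^Tcg$, $g^Tbg$, $\det(g)u$. Also $\det b=\delta u^2$. So $(b,u,S_1,\dots,S_{m-2})$ defines an equivariant morphism $X\to B\times\mathrm{Sym}^{m-2}$.

Let $\Omega'$ be the open subset of the target where $S_1,\dots,S_{m-2}$ are invertible and $y=c^{-1}b$ has distinct eigenvalues. It is dense, and it is invariant because $g$ sends $y$ to $g^{-1}yg$. Over a point of $\Omega'$ consider the vector space
$$\mathcal E_y=\{S\in\mathrm{Sym}:\ Sy=y^TS\}.$$
If $y$ is diagonal, this is the space of diagonal matrices. Hence $\mathcal E_y$ has dimension $d$ at every geometric point, and its general element is invertible. These spaces form an equivariant vector bundle $\mathcal E$ over $\Omega'$.

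Given an invertible $S\in\mathcal E_y$, put
$$S_{m-1}=S,\qquad S_m=Sy,\qquad w=u\det S_2\det S_4\cdots\det S_{m-1}.$$
Then $S_m$ is symmetric and we have a point of $X$. This identifies the open subset $\det S\ne0$ of $\mathcal E$ with the preimage of $\Omega'$ in $X$. ∎

We now use that $d$ is 2 or 4. Set $U=\mathrm{Sym}$ if $d=2$, and $U=\mathrm{Alt}$ if $d=4$. The element $-1\in GL_d$ acts trivially on $X$, $B$, $\mathrm{Sym}$ and $\mathrm{Alt}$. Put $H=GL_d/\{\pm1\}$.

**Lemma 2.2.** *The group $H$ acts generically freely on $B\times U$, and $F(B\times U)^H$ is rational over $F$.*

*Proof.* Send $(b,u)$ to the skew symmetric part of $b$. The nonsingular elements of $\mathrm{Alt}$ form a homogeneous space of $GL_d$. The standard one, $J$, has determinant 1 and stabilizer $Sp_d$. The matrices with skew symmetric part $J$ are the $J(1+k)$ with $k\in\mathfrak{sp}_d$. It is therefore enough to prove both assertions for $PSp_d$ acting on $B_1\times U$, where
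$$B_1=\{(k,u)\in\mathfrak{sp}_d\times\mathbb A^1:\ \det(1+k)=\delta u^2\ne0\}.$$
Here $k$ is conjugated and $u$ is fixed.

Let $T_0$ be a split maximal torus of $PSp_d$, with Lie algebra $\mathfrak t_0$ and Weyl group $W_0$. In the usual notation, the nonzero weights of $U$ are $\pm2\epsilon_1$ if $d=2$, and $\pm(\epsilon_1+\epsilon_2)$, $\pm(\epsilon_1-\epsilon_2)$ if $d=4$. In either case they have multiplicity one and are, up to sign, a basis of the character lattice of $T_0$. In particular $T_0$ acts faithfully on $U$. By 0.2, the action on $\mathfrak{sp}_d\times U$, and so on $B_1\times U$, is generically free.

Choose coordinates on $U$ which are weight vectors, writing $z_\gamma$ for the one of weight $\gamma\ne0$. Then $F(U)^{T_0}$ is freely generated by the coordinates of weight zero and the products $z_\gamma z_{-\gamma}$. The linear span of these generators is stable under $W_0$, which acts faithfully on $\mathfrak t_0$. By 0.2 and 0.1 b),
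$$F(\mathfrak{sp}_d\times U)^{PSp_d}=F(\mathfrak t_0)^{W_0}(t_1,\dots,t_s)=F(c_1,\dots,c_{d/2},t_1,\dots,t_s)$$
with algebraically independent generators, where
$$\det(\lambda+k)=\lambda^d+c_1\lambda^{d-2}+\dots+c_{d/2}.$$

The invariant field of $B_1\times U$ is obtained from this one by adjoining $u$, subject to
$$1+c_1+\dots+c_{d/2}=\delta u^2.$$
This equation eliminates $c_1$, and the field is rational. ∎

*Remark.* The last step, a quadratic extension whose equation is linear in the coefficients of a characteristic polynomial, also appears in the solution of Noether's problem for alternating groups in [STZ].

**Theorem 2.3.** *$F(\mathfrak g\times\mathrm{Gr})^G$ is rational over $F$.*

*Proof.* As $m\ge3$, the representation $\mathrm{Sym}^{m-2}\times\mathrm{Alt}^m$ has $U$ as a direct summand. By 2.2 and 0.1 b), $H$ acts generically freely on $B\times\mathrm{Sym}^{m-2}\times\mathrm{Alt}^m$, with rational invariant field. By 2.1 and 0.1 b), $F(X\times\mathrm{Alt}^m)^H$ is rational as well. Now apply 1.2. ∎

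**Theorem 2.4.** *a) $F(\mathfrak g^2)^G$ becomes rational over $F$ after adjoining $d(n-d)$ indeterminates.*

*b) If $V'$ is a representation of $G$ of dimension at least $d(n-d)$, then $F(\mathfrak g^2\oplus V')^G$ is rational. In particular, $F(\mathfrak g^r)^G$ is rational for $r\ge3$.*

*c) If $V'$ is a generically free representation of $G$, then $F(V')^G$ is stably rational.*

*Proof.* By 0.2, $G$ acts generically freely on $\mathfrak g^2$ and on $\mathfrak g\times\mathrm{Gr}$. The field $F(\mathfrak g^2\times\mathrm{Gr})^G$ is rational over $F(\mathfrak g\times\mathrm{Gr})^G$ by 0.1 b), hence over $F$ by 2.3. By 0.1 a) and 0.4, it is also rational over $F(\mathfrak g^2)^G$, of transcendence degree $d(n-d)$. This proves a).

Part b) follows from a) and 0.1 b), with the inequality $d(n-d)\le n^2/4\le\dim\mathfrak g$. For c), the field $F(\mathfrak g^2\oplus V')^G$ is rational over both $F(\mathfrak g^2)^G$ and $F(V')^G$. ∎

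The deduction of c) from a) applies to any inner form of $G$, so parts b) and c) of the main theorem are proved.

## Section Three: Finding indeterminates

For the rest of the paper $\ell$ is odd, so $d=2$ and $\dim\mathrm{Gr}=4\ell-4$. In this section we show that $F(\mathfrak g^2)^G$ is a rational extension, of large transcendence degree, of a subfield $K_0$.

Choose an orthogonal decomposition $V=V_1\perp\dots\perp V_\ell$ into planes. Let $T\subset G$ be the image of $\prod SO(V_i)$. It is a maximal torus, and its normalizer $N$ permutes the $V_i$. This gives a homomorphism from $N$ to the symmetric group $\mathfrak S_\ell$. Identifying $\mathfrak g$ with $\wedge^2V$, we have
$$\mathfrak g=\mathfrak t\oplus E,\qquad\mathfrak t=\bigoplus_i\wedge^2V_i,\qquad E=\bigoplus_{i<j}E_{ij},\qquad E_{ij}\cong V_i\otimes V_j.$$

Let $C\subset T$ be the image of $\{\pm1\}^\ell$, where $(\varepsilon_i)$ acts on $V_i$ by $\varepsilon_i$. It acts on $E_{ij}$ by the scalar $\varepsilon_i\varepsilon_j$. Thus $\bar N=N/C$ acts on
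$$\mathcal P=\prod_{i<j}\mathbb P(E_{ij}),$$
and we set $K_0=F(\mathcal P)^N$.

The Plücker embedding followed by the projection $\wedge^2V\to\mathfrak t$ gives an $N$ equivariant rational map $p:\mathrm{Gr}\dashrightarrow\mathbb P(\mathfrak t)$. If a plane is the image of a map $F^2\to V$ with components $\phi_i:F^2\to V_i$, then $p$ sends it to
$$(\det\phi_1:\dots:\det\phi_\ell).\tag{3}$$
In particular $p$ is dominant.

**Lemma 3.1.** *The actions of $N$ on $\mathrm{Gr}$, of $\bar N$ on $\mathcal P$, and of $N$ on $E$ are generically free.*

*Proof.* We may work over $\bar F$. Let $\pm e_i$ be the weights of $\prod SO(V_j)$ on $V_i$. The Weyl group $N/T$ consists of the signed permutations of the $e_i$ with an even number of sign changes. As $\ell$ is odd, it does not contain $-1$, and so acts faithfully on $\mathbb P(\mathfrak t)$. Since $T$ acts faithfully on $\mathrm{Gr}$ and $p$ is dominant, the first assertion follows.

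The character lattice of $T/C$ is spanned by the $2e_i$. The space $E_{ij}$ has coordinates $z_\alpha$ of weights $\alpha=\pm e_i\pm e_j$. The function $z_{e_i+e_j}/z_{-e_i+e_j}$ on $\mathcal P$ has weight $2e_i$, so $T/C$ acts faithfully. The functions
$$\rho_{ij}=\frac{z_{e_i+e_j}\,z_{-e_i-e_j}}{z_{e_i-e_j}\,z_{-e_i+e_j}}$$
are $T$ invariant and algebraically independent. The signed permutation $e_i\mapsto s_ie_{\sigma(i)}$ sends $\rho_{ij}$ to a scalar multiple of $\rho_{\sigma(i)\sigma(j)}^{s_is_j}$. If it fixes every $\rho_{ij}$, then $\sigma$ fixes every pair and all the $s_i$ are equal. Since $\ell\ge3$ is odd, it is the identity. This proves the second assertion.

The third follows from the second, because $C$ acts freely on $E^0=\prod(E_{ij}\setminus\{0\})$. ∎

Let $P$ be the permutation $\mathfrak S_\ell$ lattice with basis the pairs $\{i,j\}$, and let $u_1,\dots,u_\ell$ be the permuted basis of $\mathbb Z^\ell$. Define $\partial:P\to\mathbb Z^\ell$ by $\partial\{i,j\}=u_i+u_j$, and put $\Lambda=\partial^{-1}(2\mathbb Z^\ell)$. This is the symmetric square of the root lattice $A_{\ell-1}$, and the next lemma is due to Lemire and Lorenz [LL]. We include its short proof.

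**Lemma 3.2.** *As $\mathfrak S_\ell$ lattices, $\Lambda\oplus\mathbb Z^\ell\oplus\mathbb Z\cong P\oplus\mathbb Z^\ell\oplus\mathbb Z$.*

*Proof.* Put $\mathbf 1=\sum u_i$, and define
$$\pi:P\oplus\mathbb Z^\ell\oplus\mathbb Z\to\mathbb Z^\ell,\qquad\pi(a,v,k)=\partial a-2v+k\mathbf 1.$$
Since $\partial\sum_{j\ne i}\{i,j\}=(\ell-2)u_i+\mathbf 1$, the map
$$u_i\mapsto\Big(\sum_{j\ne i}\{i,j\},\ \frac{\ell-3}{2}\,u_i,\ -1\Big)$$
is an equivariant section of $\pi$.

If $\pi(a,v,k)=0$, then summing coordinates shows that $k\ell$, and so $k$, is even. Hence $a\in\Lambda$. Conversely, any $a\in\Lambda$ and even $k$ determine a unique $v$ with $\pi(a,v,k)=0$. So the kernel of $\pi$ is isomorphic to $\Lambda\oplus\mathbb Z$. ∎

Let $\bar\xi$ be the generic torsor of the action of $\bar N$ on $\mathcal P$. It is defined over $K_0$.

**Proposition 3.3.** *a) $F(\mathfrak g^2)^G$ is rational over $K_0$, of transcendence degree $\ell(\ell+3)/2$.*

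*b) The torsor $\bar\xi$ is induced from an $N$ torsor $\xi$ over $K_0$.*

*Proof.* Let $R$ be the split torus which scales each $E_{ij}$ separately. Its character lattice is $P$, and $E^0\to\mathcal P$ is an $R$ torsor. The group $C$ embeds in $R$ by $(\varepsilon_i)\mapsto(\varepsilon_i\varepsilon_j)$, and the characters trivial on $C$ are exactly the elements of $\Lambda$.

Thus $E^0/C\to\mathcal P$ is an $R/C$ torsor. It is compatible with the action of $\bar N$, which acts on $R/C$ through $\mathfrak S_\ell$. Descending along $\bar\xi$, we obtain a torsor $\mathcal T$ over $K_0$ under the torus $R'={}_{\bar\xi}(R/C)$, with function field $F(E)^N$. The character lattice of $R'$ is $\Lambda$, with Galois action through $\mathfrak S_\ell$. By 3.2 and 0.3, $\mathcal T$ is trivial, and $F(E)^N$ becomes rational over $K_0$ after adjoining $\ell+1$ indeterminates.

By 0.2 we have $F(\mathfrak g^2)^G=F(\mathfrak t\oplus\mathfrak t\oplus E)^N$. By 3.1 and 0.1 b), this is rational over $F(E)^N$ of transcendence degree $2\ell\ge\ell+1$. So it is rational over $K_0$, of transcendence degree $\binom\ell2+2\ell$. This is a).

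For b), the preimage of $\bar\xi$ in $E^0$ is an $N$ torsor over $\mathcal T$. Its fiber $\xi$ over a $K_0$ point of $\mathcal T$ maps equivariantly to $\bar\xi$, and so $\xi/C\cong\bar\xi$. ∎

## Section Four: Removing the Grassmannian

We cannot simply combine 2.4 a) with 3.3 a), since the former concerns $F(\mathfrak g^2)^G$ and not $K_0$. We must show that $4\ell-4$ indeterminates already make $K_0$ rational. To do so we examine the field
$$K_1=F(\mathcal P\times\mathrm{Gr})^N$$
through each of the two projections.

**Lemma 4.1.** *$K_1$ is rational over $F$.*

*Proof.* Put $L=F(\mathrm{Gr})^N$. By 3.1 there is a generic $N$ torsor $\zeta$ over $L$. The field
$$F(\mathfrak t\times\mathrm{Gr})^N=F(\mathfrak g\times\mathrm{Gr})^G$$
is rational over $F$ by 2.3, and rational over $L$ of transcendence degree $\ell$ by 0.1 b). So $L$ becomes rational after adjoining $\ell$ indeterminates.

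By 0.1 a), $K_1=L({}_\zeta\mathcal P)$. Now $E$ is a free module of rank 4 over the split étale algebra $\prod_{i<j}F$, and $N$ acts compatibly on the algebra and the module. Hence ${}_\zeta E$ is free of rank 4 over an étale $L$ algebra of degree $\binom\ell2$, and ${}_\zeta\mathcal P$ is the Weil transfer of $\mathbb P^3$ from this algebra to $L$. So $K_1/L$ is rational of transcendence degree $3\binom\ell2\ge\ell$. ∎

**Lemma 4.2.** *$K_1$ is rational over $K_0$, of transcendence degree $4\ell-4$.*

*Proof.* Take $\xi$ as in 3.3 b) and put $Y={}_\xi\mathrm{Gr}$. By 0.4, applied to the $G$ torsor induced from $\xi$, the variety $Y$ is rational over $K_0$ of dimension $4\ell-4$. Applying 0.1 a) to $\bar N$ acting on $\mathcal P\times(\mathrm{Gr}/C)$ gives
$$K_1=K_0(Y/{}_\xi C).$$
We will show that this field is isomorphic to $K_0(Y)$ over $K_0$.

Let $\Theta=\mathbb G_m^\ell/\mathbb G_m\subset PGL(V)$ be the torus which scales each $V_i$ separately. It acts faithfully on $\mathrm{Gr}$, is normalized by $N$, and has 2 torsion subgroup $\Theta[2]=C$. Let $M$ be the étale $K_0$ algebra of degree $\ell$ obtained by twisting $F^\ell$ by $\xi$. Then
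$$\Theta'={}_\xi\Theta=R_{M/K_0}(\mathbb G_m)/\mathbb G_m$$
acts faithfully, and so generically freely, on $Y$. Also ${}_\xi C=\Theta'[2]$.

Put $K_2=K_0(Y)^{\Theta'}$, and let $\eta$ be the generic $\Theta'$ torsor over $K_2$. Then
$$K_0(Y)=K_2(\eta),\qquad K_1=K_2(\eta/\Theta'[2]).\tag{4}$$
Squaring identifies $\Theta'/\Theta'[2]$ with $\Theta'$. This makes $\eta/\Theta'[2]$ a $\Theta'$ torsor, whose class is $2[\eta]$.

Next we twist the map $p$. The space $\mathfrak t$ is a free module of rank one over $F^\ell$, compatibly with $N$, so ${}_\xi\mathfrak t\cong M$ as an $M$ module. The open subset of $\mathbb P(\mathfrak t)$ where no coordinate vanishes therefore twists to the trivial torsor $\Theta'$. By (3), $p$ twists to a morphism $p'$ from a dense invariant open subset of $Y$ to $\Theta'$ satisfying
$$p'(\theta y)=\theta^2p'(y)\qquad(\theta\in\Theta').$$
This morphism trivializes $\eta/\Theta'[2]$, so $2[\eta]=0$.

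On the other hand, Hilbert's theorem 90 gives
$$H^1(K_2,\Theta')=\ker\big(\operatorname{Br}(K_2)\to\operatorname{Br}(M\otimes_{K_0}K_2)\big),$$
and corestriction shows that this group is killed by $\ell$. As $\ell$ is odd, $[\eta]=0$. Thus both torsors in (4) are trivial, and both fields are isomorphic over $K_2$ to $K_2(\Theta')$. ∎

**Theorem 4.3.** *If $\ell\ge3$ is odd, then $F(\mathfrak g^r)^G$ is rational over $F$ for every $r\ge2$.*

*Proof.* By 4.1 and 4.2, $K_0$ becomes rational over $F$ after adjoining $4\ell-4$ indeterminates. By 3.3, $F(\mathfrak g^2)^G$ is obtained from $K_0$ by adjoining $\ell(\ell+3)/2$ indeterminates. Since
$$\frac{\ell(\ell+3)}2-(4\ell-4)=\frac{\ell^2-5\ell+8}{2}>0,$$
this field is rational. The case $r>2$ follows from 0.1 b). ∎
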